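\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\SO}{\mathrm{SO}(3)}
\newcommand{\SU}{\mathrm{SU}(2)}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\kk}{\Bbbk}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\Prim}{\mathrm{P}}
\newcommand{\Conf}{\mathrm{Conf}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\PMod}{\mathrm{PMod}}
\newcommand{\Sk}{\mathrm{Sk}}
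\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\cupp}{\mathrm{cup}}
\newcommand{\capp}{\mathrm{cap}}
\newcommand{\ua}{\underline{a}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\im}{im}

\title[Geometric construction in all genera]{Geometric construction of the $\SO$ and $\SU$ modular functors in all genera}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We realize the $\SO$ and $\SU$ quantum representations of mapping class groups, for every genus, level and coloring, as entire cohomology groups of configuration spaces, with coefficients in a local system of finite monodromy. We also compute the image of compactly supported cohomology in the middle degree. It is the tensor product of the quantum representation with the primitive middle cohomology of the Jacobian, and its intersection form is proportional to the product of the natural forms. In genus $0$ and odd level, this second statement is a theorem of Godfard.
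\end{abstract}

\maketitle

\section{Introduction}

Godfard proved in \cite{God24} that the $\SO$ modular functors in genus $0$ are obtained from the abelian ones by integration over configuration spaces, and he proposed to extend this description to higher genus. We carry out this extension, for every genus and for both $\SO$ and $\SU$. In positive genus his formula acquires an extra factor, which we compute. We also give a different formula, which has no such factor.

\subsection{Modular functors}

Throughout, $r\geq 3$ is an integer, and either $p=2r$ (the $\SU$ theory of level $r-2$) or $p=r$ is odd (the $\SO$ theory). We fix any primitive $2p$-th root of unity $A$ and set
\[
\zeta=-A,\qquad q=\zeta^2,\qquad t=q^2,\qquad \kk=\Q(\zeta),\qquad \Lambda=\{0,\dots,r-2\}.
\]
Thus $q$ has order $p$ and $t$ has order $r$.

Let $C$ be a surface of genus $g$ with punctures $x_0,\dots,x_n$, and let $a_0,\dots,a_n\in\Lambda$ be colors with even sum. The modular functor of \cite{BHMV} gives a projective representation $\cV_g(a_0,\dots,a_n)$ over $\kk$ of the pure mapping class group $\PMod(C)$. Closed surfaces correspond to $n=0$ and $a_0=0$.

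The abelian modular functor gives a local system $\cL$ of rank $p^g$ on each unordered configuration space $\Conf_m(C)$ (Definition~\ref{defL}). Its monodromy is finite, of Heisenberg type. Exchanging two nearby points acts by $-t$, and a small loop around $x_i$, $i\geq 1$, acts by $t^{-a_i}$. The group $\PMod(C)$ acts projectively on the cohomology of $\cL$, by the Gauss--Manin connection.

\subsection{Geometric construction in arbitrary genus}

The quantum representation is the lowest cohomology group of $\cL$. One takes neither an image nor a subquotient.

\begin{theorem}[\ref{thmA}]
Let $d\geq\max(1,g/2)$ be an integer. Set $N=\frac12\sum_{i\geq0}a_i+(r-2)d$ and $m=N+2d+1-g$. Then $\cL$ has no cohomology on $\Conf_m(C)$ in degrees less than $N$, and
\[
H^N(\Conf_m(C);\cL)\simeq\cV_g(a_0,\dots,a_n).
\]
\end{theorem}

The range of $d$ is optimal in every genus (Remark~\ref{sharp}).

\subsection{The middle cohomology and its polarization}

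Let $\Prim^k\subset\bigwedge^k\kk^{2g}$ be the primitive part of the $k$-th cohomology group of the Jacobian. For $0\leq k\leq g$ it is an irreducible representation of $\Sp_{2g}$.

\begin{theorem}[\ref{thmB}]
Let $m=g(r-1)+\frac12(a_1+\dots+a_n-a_0)$. Then
\[
\im\bigl(H^m_c(\Conf_m(C);\cL)\to H^m(\Conf_m(C);\cL)\bigr)\simeq\cV_g(a_0,\dots,a_n)\otimes\Prim^g.
\]
The intersection form is proportional to the tensor product of the TQFT Hermitian form with the intersection form of the Jacobian.
\end{theorem}

For $g=0$ the factor $\Prim^g$ is trivial, and for $p$ odd this is the formula of \cite{God24}, up to orientation conventions. The consequences for Hodge structures are collected in Corollary~\ref{corHodge}.

\subsection{Relation to previous works}

\subsubsection*{Works in genus $0$}
The construction of \cite{God24} rests on Martel's homological model \cite{Mar22} and on cycles introduced by Bigelow \cite{Big04}. Belkale and Fakhruddin \cite{BF} proved the image formula in genus $0$ for all simple Lie algebras.

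\subsubsection*{Factorizable sheaves}
The closest earlier result in positive genus is due to Bezrukavnikov, Finkelberg and Schechtman \cite{BFS}; see \cite{FS} for a summary. They construct a Heisenberg local system, of which our $\cL$ is a topological version. For simple Lie algebras, under some restrictions on the level, they obtain conformal blocks in every genus as \emph{subquotients} of the cohomology of perverse sheaves on symmetric powers of the curve. Where their theorem applies, geometric origin is therefore due to them. Ostrik's decomposition of the adjoint representation of small quantum $\mathfrak{sl}_2$ \cite{Ost}, which is essential here, was motivated by their work. Hodge structures and semisimplicity are also known for arbitrary modular functors, through non-abelian Hodge theory \cite{God24b,God25}.

\subsubsection*{Works on homological models in positive genus}
Blanchet, Palmer and Shaukat \cite{BPS} studied mapping class group actions on Heisenberg homology. De Renzi and Martel \cite{DM} found Lyubashenko's non-semisimple representation inside it, and Andreev \cite{And} extended this to cobordisms. For $p$ odd and $n=0$, and for the small quantum group, the isomorphism of Proposition~\ref{propM}(1) is due to \cite{DM}. We rederive it because we need marked points, even $p$ and divided powers. Kerler \cite[Conjecture 18]{Ker} conjectured that the non-semisimple TQFT contains the product of the semisimple one with the cohomology of the Jacobian. Theorem~\ref{thmC} is a statement of this kind, for mapping class groups and modulo projective modules.

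\subsubsection*{Main contributions}
To our knowledge, the two exact identifications above are new in positive genus, and the first is new in genus $0$ as well. The method is to let tangles act on the twisted homology, and then to recognize the modular functor from its dimensions. We do not treat Lie algebras of higher rank. Unlike \cite{God24}, we do not compare the geometric lattices with the skein lattices.

\subsection{Outline of the paper}
Section~\ref{secMF} defines the modular functors and gives the recognition criterion. Section~\ref{secmain} states the results. Section~\ref{secQG} contains the representation theory, and Section~\ref{sechom} the homological model. The two theorems are proved in Section~\ref{secproofs}, and the corollary in Section~\ref{secHodge}.

\section{Modular functors in genus $g$}\label{secMF}

Let $\Sigma$ be a compact oriented surface of genus $g$ with one boundary component, and let $\hat\Sigma$ be obtained by capping it with a disk centered at $x_0$. We identify $C$ with the interior of $\Sigma^\circ=\Sigma\setminus\{x_1,\dots,x_n\}$. A \emph{framed} point is a point with a tangent direction. Diffeomorphisms of $\Sigma$ are the identity near $\partial\Sigma$.

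\subsection{The skein construction}

In the Verlinde algebra, with basis $(\langle c\rangle)_{c\in\Lambda}$, set $\mathbf h=\sum_\mu\langle\mu\rangle^2$. Here $\mu$ runs over $\Lambda$ if $p$ is even, and over its even elements if $p$ is odd. Then
\begin{equation}\label{handle}
\mathbf h=\sum_{c\in\Lambda\text{ even}}d_c\langle c\rangle,\qquad d_c=\frac{p}{2r}(r-1-c).
\end{equation}
The dimension of $\cV_g(a_0,\dots,a_n)$ is the coefficient of $\langle a_0\rangle$ in $\mathbf h^g\langle a_1\rangle\cdots\langle a_n\rangle$. We set $\cV_g=0$ when the sum of the colors is odd.

Let $\Sk(\Sigma)$ be the category whose objects are the finite sets $X$ of framed points of $\Sigma$, and whose morphisms are Kauffman bracket skeins in $\Sigma\times[0,1]$, modulo those containing the Jones--Wenzl idempotent $f_{r-1}$. For a linear functor $J$ from $\Sk(\Sigma)$ to vector spaces, the value of $J$ on points colored by $a_1,\dots,a_n$ is by definition the image of $f_{a_1}\otimes\dots\otimes f_{a_n}$.

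Each $b\in\Lambda$ gives a functor $\cV^b\colon X\mapsto\cV_g(b,1,\dots,1)$. For $\chi\in H^1(\Sigma;\pm1)$, let $\cV^b_\chi$ be its twist by the holonomy of $\chi$ along tangles.

\begin{lemma}\label{lemskein}
The functors $\cV^b$ (for $p$ even), or $\cV^b_\chi$ (for $p$ odd), are absolutely simple and pairwise non-isomorphic. Every linear functor from $\Sk(\Sigma)$ to finite-dimensional spaces is a direct sum of them. Their non-zero values at $\varnothing$ are pairwise non-isomorphic absolutely simple modules over $\End(\varnothing)$.
\end{lemma}

\begin{proof}
We use the bases and the gluing theorem of \cite[4.11, 1.14]{BHMV}. By fusion of strands, $\Hom(X,X')$ is spanned by the admissible colorings of a spine of the handlebody $\Sigma\times[0,1]$. For $p$ even, these form a basis of the TQFT space of its boundary. By gluing along $\partial\Sigma$, this space is $\bigoplus_b\Hom(\cV^b(X),\cV^b(X'))$.

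For $p$ odd, the color $r-2$ is invertible and is identified with $0$ by the TQFT. Replacing $c$ by $r-2-c$ along a cycle of the spine therefore only rescales the corresponding vector. So the colorings in any one homology class modulo $2$ form a basis of the TQFT space. A Fourier transform on $H_1(\Sigma;\Z/2)$ gives $\Hom(X,X')\simeq\bigoplus_{b,\chi}\Hom(\cV^b_\chi(X),\cV^b_\chi(X'))$.

In both cases $\Sk(\Sigma)$ is a full subcategory of a finite product of categories of vector spaces, and the statements follow.
\end{proof}

We call $J$ \emph{equivariant} if each diffeomorphism $f$ of $\Sigma$ induces isomorphisms $J(X)\to J(fX)$ intertwining each tangle with its image. These are to be defined, and multiplicative in $f$, up to a scalar independent of $X$. When $f$ is isotopic to the identity, they must be given by the braid traced by the isotopy. The functors $\cV^b$ are equivariant.

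\begin{proposition}\label{recognition}
Let $J$ be equivariant, $b\in\Lambda$ and $\nu\leq\binom{2g}{g}$. Assume that for all $a\in\Lambda$ the value of $J$ on one point colored $a$ has dimension $\nu\dim\cV_g(b,a)$. Then $J\simeq\cV^b\otimes\cN$ equivariantly, where $\cN$ is a projective representation of $\Mod(\Sigma)$ of dimension $\nu$.
\end{proposition}

\begin{proof}
The matrix $(\dim\cV_g(b',a))_{b',a}$ is that of multiplication by $\mathbf h^g$. It is invertible, since $\mathbf h$ acts by the identity plus a sum of squares of real symmetric matrices. Hence $J$ has exactly $\nu$ simple summands, all with color $b$. If $g\geq1$, the $4^g-1>\nu$ non-trivial classes $\chi$ form a single $\Mod(\Sigma)$-orbit, so none of them occurs. Thus $J\simeq\cV^b\otimes\cN$ for a vector space $\cN$. By Schur's lemma, each diffeomorphism acts by a tensor product. Its factor on $\cN$ is scalar if it is isotopic to the identity.
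\end{proof}

\subsection{The abelian modular functor}

The $\Z$-graded vector spaces, with braiding $\zeta^{ww'}$ and twist $\zeta^{w^2}$, form a ribbon category. It maps onto a pointed modular category with group $\Z/p$ (see \cite{MOO}).

Fix $*\in\partial\Sigma$. Let $x$ be a configuration of framed points of $\Sigma$ carrying integer \emph{charges} $w_j$, and give $*$ the opposite of the total charge. Let $\cA(x)$ be the Reshetikhin--Turaev space \cite{Tur} of $\hat\Sigma$ with these points. It has dimension $p^g$ and the following standard properties.
\begin{itemize}
\item Framed graphs in $\Sigma\times[0,1]$ with conserved charge act. So $\cA$ is a local system, and a counterclockwise exchange of two points contributes $\zeta^{ww'}$. Nearby points can be merged or split, and points can be \emph{emitted} or \emph{absorbed} at $*$.
\item Simple closed curves of charge $1$ act on $\cA(\varnothing)$ by operators whose $p$-th power is $1$. Two of them commute up to $q$ to the power of their intersection number. They generate a finite Heisenberg group, which acts absolutely irreducibly.
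\item Diffeomorphisms act projectively, compatibly with graphs.
\end{itemize}

Choose a nowhere vanishing vector field $\xi$ on $\Sigma$. Let $\theta_j\in\mathbb R/\Z$ be the angle from $\xi$ to the framing of the $j$-th point. Let $\mathcal K_\xi$ be the pullback by $\sum_jw_j\theta_j$ of the rank one local system on $\mathbb R/\Z$ with monodromy $\zeta^2$.

\begin{definition}\label{defL}
Set $\cL=\cA\otimes\mathcal K_\xi\otimes\epsilon$, where $\epsilon$ is the sign of the permutation of the points. A full turn of the framing of a point of charge $w$ acts by $\zeta^{w(w+2)}$, so points of charge $-2$ need no framing. We give charge $a_i$ to $x_i$ for $1\leq i\leq n$, and charge $-2$ to $m$ moving points. This defines $\cL$ on $\Conf_m(\Sigma^\circ)$ and on $\Conf_m(C)$.
\end{definition}

\begin{lemma}\label{lift}
Each diffeomorphism $f$ of $\Sigma$ lifts to isomorphisms $\cL(x)\to\cL(fx)$ commuting with parallel transport, merging, emission and absorption. The lift is unique up to one scalar.
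\end{lemma}

\begin{proof}
The action on $\cA$ gives such a lift, except that $\xi$ is replaced by $f_*\xi$. The angle between these fields is a map $(\Sigma,\partial\Sigma)\to(\mathbb R/\Z,0)$. Let $\gamma$ be a regular fiber in the interior. The systems $\mathcal K_\xi$ and $\mathcal K_{f_*\xi}$ differ by a factor $\zeta^{\pm2w}$ whenever a point of charge $w$ crosses $\gamma$. The operator of the curve $\gamma$ on $\cA(x)$ jumps by the same factor. With the appropriate orientation of $\gamma$, it therefore identifies the two versions of $\cL$.

Two lifts differ by an automorphism which is determined by its value on $\cA(\varnothing)$. This value commutes with the Heisenberg group, so it is a scalar.
\end{proof}

Rotations of the $x_i$ and the twist along $\partial\Sigma$ act by scalars on the homology of $\Conf_m(C)$. So $\PMod(C)$ acts projectively on it.

All monodromies of $\cL$ are products of signs, powers of $\zeta$ and curve operators, with exponents given by linking numbers. Hence $\cL$ is the specialization of a local system where $\zeta$ is an indeterminate and the fiber is the quantum torus of $H_1(\Sigma;\Z)$ over $\Z[\zeta^{\pm1}]$. We call this the \emph{generic situation}. We only use it to compute divided powers.

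\section{Main results on the geometric construction}\label{secmain}

Let $g,n\geq0$, and let $a_0,\dots,a_n\in\Lambda$ have even sum. Isomorphisms below are isomorphisms of projective representations of $\PMod(C)$ over $\kk$.

\begin{theorem}\label{thmA}
Let $d\geq\max(1,g/2)$ be an integer, and set
\[
N=\frac{a_0+\dots+a_n}{2}+(r-2)d,\qquad m=N+2d+1-g.
\]
Then $H^k(\Conf_m(C);\cL)=0$ for $k<N$, and $H^N(\Conf_m(C);\cL)\simeq\cV_g(a_0,\dots,a_n)$.
\end{theorem}

Let $h$ be the TQFT Hermitian form, and let $Q$ be the sesquilinear intersection form on $\Prim^g$. The Hermitian form of the abelian theory defines an intersection form $s$ on $H^m_c(\Conf_m(C);\cL)$. Its kernel is the kernel of the map to $H^m$.

\begin{theorem}\label{thmB}
Let $m=g(r-1)+\frac12(a_1+\dots+a_n-a_0)$, and assume $m\geq0$. Then
\[
\cH:=\im\bigl(H^m_c(\Conf_m(C);\cL)\to H^m(\Conf_m(C);\cL)\bigr)\simeq\cV_g(a_0,\dots,a_n)\otimes\Prim^g.
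\]
Under this isomorphism $s$ is a non-zero multiple of $h\otimes Q$.
\end{theorem}

The representation $\cV_g(a_0,\dots,a_n)$ becomes a linear local system $\cV$, over a cyclotomic field, on a torus bundle $\mathcal M$ over $\mathcal M_{g,n+1}$ \cite[Chapter 6]{BK}.

\begin{corollary}\label{corHodge}
On a finite \'etale cover of $\mathcal M$, the system $\cL$ extends with finite monodromy to the family $\pi$ of configuration spaces, and the following hold.
\begin{enumerate}
\item For $m$ as in Theorem~\ref{thmA}, $\cV\simeq R^N\pi_*\cL$. Consequently $\cV$ is of geometric origin on $\mathcal M$ and preserves a lattice over a ring of algebraic integers.
\item For $m$ as in Theorem~\ref{thmB}, $\cV\otimes\Prim^g\simeq\im(R^m\pi_!\cL\to R^m\pi_*\cL)$. This is an integral variation of Hodge structures of weight $m$, polarized by a multiple of $h\otimes Q$.
\end{enumerate}
\end{corollary}

\section{The quantum group}\label{secQG}

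\subsection{Modules}

We normalize the generators of quantum $\mathfrak{sl}_2$ as in \cite{FS}:
\[
KE=tEK,\qquad KF=t^{-1}FK,\qquad EF-tFE=1-K^{-2},
\]
with $\Delta(Z)=Z\otimes1+K^{-1}\otimes Z$ for $Z=E,F$. Our $E$ is $(q-q^{-1})K^{-1}$ times the usual one. We write $[k]=1+t+\dots+t^{k-1}$ and $Z^{(k)}=Z^k/[k]!$.

Let $U$ be Lusztig's form with divided powers, specialized to $\kk$, with $K^p=1$. Its modules are taken finite-dimensional and graded by integer weights, with $K=q^w$ in weight $w$. Let $L(\lambda)$ be the simple module of highest weight $\lambda$, and write $V_c=L(c)$ for $c\leq r-1$. We use the following standard facts (see \cite[Chapter 11]{CP}, \cite{AT}).

\begin{itemize}
\item[(Q1)] $L(c+jr)\simeq V_c\otimes L(jr)$. The operators $E$ and $F$ vanish on $L(jr)$, and $E^{(r)},F^{(r)}$ act as on the $(j+1)$-dimensional simple $\SL_2$-module $S^j$, up to non-zero scalars. The $L(jr)$ multiply like the $S^j$.
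\item[(Q2)] Projective modules are injective, form a tensor ideal containing $V_{r-1}$, and are free over $\kk[F]/F^r$. The indecomposable ones have the form $Z\otimes L(jr)$, where $Z$ has weights at most $2r-2$. For $c,c'\in\Lambda$, the module $V_c\otimes V_{c'}$ is the sum of the Verlinde product and a projective module.
\item[(Q3)] Suppose all weights of a module are even and at most $2r-2$. Then it is a sum of copies of $V_{r-1}$ and of \emph{$c$-components}, for $c\in\Lambda$ even, with composition factors $V_c$ and $L(2r-2-c)$. A $c$-component is a sum of copies of five indecomposables: the two simple modules, two non-split extensions dual to each other, and a self-dual projective $T_c$ with factors $V_c,L(2r-2-c),V_c$.
\end{itemize}

\subsection{The adjoint representation}

Let $\mathfrak u\subset U$ be the subalgebra generated by $E,F,K$. It has basis $z=F^kK^iE^l$ with $0\leq k,l<r$ and $i\in\Z/p$. It is stable under the adjoint action of $U$, and we call this module $\ad$. The defining relations give
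\begin{align}
\ad F(z)&=(1-t^{k-i})F^{k+1}K^iE^l-t^{k-l}[l]\,F^kK^i(1-t^{l-1}K^{-2})E^{l-1},\label{adF}\\
\ad E(z)&=[k]\,F^{k-1}K^i(1-t^{k-1}K^{-2})E^l+t^k(t^{-i}-t^{-l})F^kK^iE^{l+1}.\label{adE}
\end{align}

For $p$ odd the next result is Ostrik's \cite{Ost}. We keep his division into blocks and his use of self-duality, and replace his matrix computations by an argument valid for all $p$.

\begin{proposition}\label{propad}
The module $\ad$ is the direct sum of a projective module and of
\[
\bigoplus_{c\in\Lambda\ \mathrm{even}}\bigl(V_c\oplus V_c\oplus L(2r-2-c)\bigr)^{\oplus d_c}.
\]
\end{proposition}

\begin{proof}
Fix $c=2j\in\Lambda$, and set $l=r-1-j$ and $e=r-1-c$.

\emph{Step 1: blocks.} The element $\Omega=(q-q^{-1})FKE+qK+q^{-1}K^{-1}$ is central. For $\eta^p=1$, let $1_\eta$ be the idempotent on which $qK=\eta$. Then
\[
\Omega\,F^k1_\eta E^{k'}=(\eta+\eta^{-1})F^k1_\eta E^{k'}+(\text{non-zero scalar})\,F^{k+1}1_{t\eta}E^{k'+1}.
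\]
Let $B\subset\ad$ be the generalized eigenspace of multiplication by $\Omega$ for $\gamma=\eta+\eta^{-1}$. Let $1_B$ be its unit and let $\varepsilon=\#\{\eta,\eta^{-1}\}$. By the formula, $B$ has $\varepsilon$ times the character of $V_{r-1}^{\otimes2}$. So its $c$-component $B_c$ has $\varepsilon$ factors $L(2r-2-c)$ and $2\varepsilon$ factors $V_c$.

One of $\eta^{\pm1}$ equals $t^k$ times the other for some $0\leq k\leq r/2<r-j$. The formula then shows that $\Omega$ has minimal polynomial $(\Omega-\gamma)^\varepsilon$ on $1_BK^jE^j$.

The coefficient of $F^{r-1}K^{-2}E^{r-1}$ is an integral on $\mathfrak u$. It is $U$-invariant, by \eqref{adF}, \eqref{adE} and the absence of the weights $\pm2r$. The associated Frobenius pairing shows that $B_c$ is self-dual.

\emph{Step 2: a polynomial.} In this step we work in the algebra defined by the three relations above, without truncation. It is a domain, in which $\Omega$ and $K$ are algebraically independent. The vector $K^lE^l$ is killed by $\ad E$. So is $y=(\ad F)^e(K^lE^l)$, because $e-1-2l=-r$.

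By \eqref{adF}, $y$ is a combination of the $F^kK^{l-2i}E^{k+j}$ with $i,k\geq0$ and $i+k\leq e$. The coefficient for $k=e$ is $\prod_{k<e}(1-t^{k-l})\neq0$. Hence $y=\psi(\Omega,K)K^jE^j$, where $\psi$ has degree $e$ in $\Omega$ and involves only powers $K^i$ with $|i|\leq e<r$. Since $\ad E(y)=0$, we have $\psi(\Omega,t^{-1}K)=\psi(\Omega,K)$. So $\psi$ depends only on $\Omega$.

Let $j\leq\mu\leq r-2-j$. On $V_\mu$, and on its twist by $K\mapsto-K$, the element $E^l$ vanishes. So $y$ vanishes there, while $E^j$ does not. Thus $\psi$ vanishes at the numbers $\pm(q^{\mu+1}+q^{-\mu-1})$. There are $e$ distinct such numbers, so they are all the roots of $\psi$, and they are simple. Exactly $d_c$ of them are eigenvalues of $\Omega$ on $\mathfrak u$, and each of these is the value of $\Omega$ on one of these $V_\mu$.

\emph{Step 3: conclusion.} In weight $c$, the operator $F^eE^e$ has rank at most one on $T_c$ and vanishes on the other four indecomposables of (Q3). By \eqref{adE}, $(\ad E)^e(K^lE^j)$ is a non-zero multiple of $K^lE^l$. So the image of $F^eE^e$ on $B$ contains $\psi(\Omega)\kk[\Omega]1_BK^jE^j$. These are highest weight vectors of weight $c$, so they lie in $B_c$. Therefore $T_c$ occurs in $B_c$ at least $\varepsilon-\mathrm{ord}_\gamma\psi$ times.

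If $\psi(\gamma)\neq0$, this gives $B_c=T_c^{\oplus\varepsilon}$. If $\psi(\gamma)=0$, then $\varepsilon=2$ and $T_c$ occurs. In this case $1_BK^jE^j$ generates a copy of $V_c$ that injects into $\End(V_\mu)$. The $c$-component of $\End(V_\mu)$ has no weight $2r-2-c$, so it is semisimple. Hence this $V_c$ is a direct summand of $B_c$. A complement of $T_c\oplus V_c$ is self-dual of length two, so it is $V_c\oplus L(2r-2-c)$.
\end{proof}

For $b\in\Lambda$ and $j\geq0$, set
\[
L_{b,j}=\begin{cases}L(b+jr)&\text{if $j$ is even,}\\ L(r-2-b+jr)&\text{if $j$ is odd.}\end{cases}
\]
These are all the non-projective simple modules. For a module $Z$, let $J_{b,j}(Z)$ be the quotient of $\Hom_U(L_{b,j},Z)$ by the maps factoring through a projective module.

Write $\kk^{2g}=H_1\oplus\dots\oplus H_g$ as a sum of symplectic planes. The Lefschetz decomposition of $\bigwedge\kk^{2g}$ reads, as a representation of $\SL_2^g\times\SL_2$,
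\begin{equation}\label{lefschetz}
\bigotimes_{i=1}^g(H_i\oplus S^1)\simeq\bigoplus_{j=0}^g\Prim^{g-j}\otimes S^j.
\end{equation}

\begin{corollary}\label{cordim}
For $a_i\in\Lambda$, the module $\ad^{\otimes g}\otimes V_{a_1}\otimes\dots\otimes V_{a_n}$ is the sum of a projective module and of the modules $L_{b,j}$ with $j\leq g$. The multiplicity of $L_{b,j}$ is $\dim\cV_g(b,a_1,\dots,a_n)\cdot\dim\Prim^{g-j}$.
\end{corollary}

\begin{proof}
We compute up to projective summands. By Proposition~\ref{propad} and \eqref{handle}, $\ad$ equals $\mathbf h\otimes(V_0\oplus V_0\oplus V_{r-2}\otimes L(r))$. Also $L_{b,j}$ equals $V_b\otimes V_{r-2}^{\otimes j}\otimes L(jr)$, and $V_{r-2}^{\otimes2}$ equals $V_0$. Now apply (Q1), (Q2) and \eqref{lefschetz}.
\end{proof}

\section{Homologies of configuration spaces}\label{sechom}

\subsection{Semi-relative homologies}

Divide $\partial\Sigma$ into two arcs $\partial_+$ and $\partial_-$, where $\partial_+$ starts at $*$ for the boundary orientation. Let $\Conf_m^-$ be the set of configurations meeting $\partial_-$, and set
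\[
W_!=\bigoplus_mH_m(\Conf_m(\Sigma^\circ),\Conf_m^-;\cL),\qquad
W_*=\bigoplus_mH^{BM}_m(\Conf_m(\Sigma^\circ),\Conf_m^-;\cL).
\]
Let $M=M(\Sigma;\ua)$ be the image of $W_!\to W_*$, where $\ua=(a_1,\dots,a_n)$. We give the part of degree $m$ the weight
\begin{equation}\label{weight}
w=2g(r-1)+a_1+\dots+a_n-2m.
\end{equation}
The part of degree $0$ is a space $S$ of dimension $p^g$.

Write $\Sigma$ as a boundary connected sum, in any order, of one-holed tori and of disks containing one $x_i$. In each torus choose two disjoint arcs $\alpha,\beta$, with ends on $\partial_-$, that cut it into a disk. In each disk choose an arc $\omega_i$, with ends on $\partial_-$, going around $x_i$.

By Bigelow's argument (\cite{Big04}; see also \cite{Mar22,BPS}), for any local system the relative Borel--Moore homology is concentrated in degree $m$. It is a sum of copies of the fiber, indexed by the cells obtained by distributing the $m$ points on the arcs $\alpha,\beta$ and on segments joining the $x_i$ to $\partial_-$. By Poincar\'e duality, $W_!$ is a sum of copies of $S$ indexed by the products of parallel copies of the arcs $\alpha,\beta,\omega_i$. The factor $\epsilon$ of $\cL$ cancels the signs arising from reordering such products.

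The map $W_!\to W_*$ sends $k$ copies of $\alpha$ or $\beta$ to $[k]!$ times the corresponding cell. Up to a unit, it sends $k$ copies of $\omega_i$ to $[k]!\prod_{u=0}^{k-1}(1-t^{u-a_i})$ times the corresponding cell \cite{Mar22,God24}. So $M$ is spanned by the cells with fewer than $r$ points on each $\alpha,\beta$ and at most $a_i$ points on the $i$-th segment.

Let $F^{(k)}$ act on $W_*$ by emitting $k$ points at $*$ and letting them run along an arc parallel to $\partial_+$. Then $F^k=[k]!F^{(k)}$, also in the generic situation. These operators define an action of the algebra
\[
\Gamma=\Gamma_0\otimes\kk[F^{(r)}],\qquad\Gamma_0=\kk[F]/F^r.
\]
Let $E$ be the boundary map, followed by sliding the exiting point along $\partial_-$ to $*$ and absorbing it. We count the initial end of an arc positively. All these operators commute with diffeomorphisms.

\subsection{A cellular complex}

The following use of the Fox--Neuwirth--Fuks stratification is that of \cite{God24} for disks; compare also \cite{BS}.

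\begin{proposition}\label{propbar}
There are equivariant isomorphisms
\[
H^{m-i}(\Conf_m(C);\cL)\simeq\Tor_i^\Gamma(\kk,W_*)_w,\qquad
H^m_c(\Conf_m(C);\cL)\simeq(W_!)_w\cap\bigcap_{k\geq1}\ker E^{(k)},
\]
where $w$ is given by \eqref{weight}. Here $E^{(k)}$ is the specialization of $E^k/[k]!$, and it commutes with diffeomorphisms. The map $H^m_c\to H^m$ is induced by $W_!\to W_*$.
\end{proposition}

\begin{proof}
Identify $C$ with the union of $\Sigma^\circ\setminus\partial_-$ and an open collar $\mathrm{int}(\partial_+)\times(0,1)$. Filter $\Conf_m(C)$ by the number $i$ of levels $\mathrm{int}(\partial_+)\times\{u\}$ that contain a point. This is a filtration by closed subsets. Each stratum is a disjoint union of products of an open cell with a configuration space of $\Sigma^\circ\setminus\partial_-$. So the Borel--Moore homology of the $i$-th stratum lies in degree $m+i$. It is the part of degree $m$ of $\Gamma_+^{\otimes i}\otimes W_*$, where $\Gamma_+$ is the augmentation ideal.

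The differential merges two consecutive levels, which is the product of $\Gamma$, or lets the innermost level reach $\partial_+$, which is the action on $W_*$. This is the bar complex. Poincar\'e duality gives the first isomorphism. It is equivariant because diffeomorphisms fix the collar.

Now exchange $\partial_+$ and $\partial_-$, replace $\cL$ by its dual, and take $i=0$. Dualizing identifies $H^m_c=H_m(\Conf_m(C);\cL)$ with the common kernel in $W_!$ of the transposes of the $F^{(k)}$. Intersecting a relative cycle with a point running along $\partial_-$ amounts to taking its boundary. So the transpose of $F$ is $E$, up to a unit in each degree. By the generic situation, the transpose of $F^{(k)}$ is $E^{(k)}$ up to a unit.
\end{proof}

\subsection{The action of the quantum group}

Cut $\Sigma$ along the arcs $\alpha,\beta,\omega_i$, and let $\Pi$ be the resulting disk adjacent to $\partial_+$. The rest of the boundary of $\Pi$, read from $*$, consists of intervals $c_0,c_1,\dots$ of $\partial_-$ alternating with sides $s_1,s_2,\dots$. The sides spell $\alpha\beta\alpha^{-1}\beta^{-1}$ for each torus and $\omega_i$ for each disk.

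Let $Y_i$ be the operator that emits a point, carries it across $\Pi$, and lets it run along a parallel copy of $s_i$. Let $G_i$ be the operator that emits a point, carries it across $\Pi$ to $c_i$, slides it back along $\partial_-$ and absorbs it. Thus $G_0=1$.

\begin{lemma}\label{relations}
We have $F=\sum_iY_i$ and
\[
Y_jY_i=tY_iY_j\ \ (i<j),\qquad EY_i-tY_iE=G_{i-1}-G_i,\qquad
G_iY_j=\begin{cases}t^2Y_jG_i&(j\leq i),\\ Y_jG_i&(j>i).\end{cases}
\]
\end{lemma}

\begin{proof}
The arc parallel to $\partial_+$ is homologous in $\Pi$, relative to $\partial_-$, to the sum of the sides. This gives the formula for $F$.

Suppose that two points are sent to two positions on the path $c_0s_1c_1\cdots$. If the farther position is filled last, the second point passes the first and leaves it on its left. This differs from the opposite order by one counterclockwise exchange, which contributes $\zeta^4=t$. This proves the first relation. It applies equally to emission towards a $c_i$.

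Absorption along $\partial_-$ is inverse to emission towards $c_0$. So absorbing after $Y_j$ gives $t$ times the result of absorbing before $Y_j$. Combining this with the rule for emission towards $c_i$ gives the third relation. Finally, in $EY_i$ either the new point exits at an end of $s_i$, which gives $G_{i-1}-G_i$, or an old point exits, which gives $tY_iE$.
\end{proof}

\begin{proposition}\label{propM}
\leavevmode
\begin{enumerate}
\item The operators $E^{(k)}$ descend to $M$ and the operators $F^{(k)}$ preserve it. They make it a $U$-module. Boundary connected sums correspond to tensor products, and
\[
M\simeq\ad^{\otimes g}\otimes V_{a_1}\otimes\dots\otimes V_{a_n}.
\]
\item The map $W_!\to M$ has a section commuting with all $E^{(k)}$, and $M$ is a direct summand of the $\Gamma$-module $W_*$.
\item The $\Gamma$-module $W_*/M$ has a filtration which is finite in each weight and split over $\Gamma_0$. Its graded pieces are modules $\ad^{\otimes g}\otimes\bigotimes_iV_{a'_i}$, $a'_i\in\Lambda$, with weights lowered by positive multiples of $r$.
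\end{enumerate}
\end{proposition}

\begin{proof}
\emph{A disk with one point of color $a$.} Here $G_1=t^{-a}$ on $S$, so $EF^kv=[k](1-t^{k-1-a})F^{k-1}v$ for $v\in S$. Thus $W_!$ is a Verma module and $M=V_a$, as in \cite{Mar22,God24}. Up to a unit, $F$ sends the $k$-th cell of $W_*$ to $[k+1](1-t^{k-a})$ times the next one. The intervals $[0,a]$, $[a+1,r-1]$, $[r,r+a],\dots$ of values of $k$ give (3), with $a'$ alternately $a$ and $r-2-a$.

\emph{A one-holed torus.} Put $x=Y_1$ and $y=Y_2$. The sides $s_3,s_4$ are $s_1,s_2$ reversed. So for $v\in S$,
\begin{equation}\label{opposite}
Y_3v=-x\tau_1v,\qquad Y_4v=-y\tau_2v,
\end{equation}
where $\tau_1,\tau_2$ are the monodromies of a moving point along simple loops dual to $\alpha,\beta$. The relation $Y_4Y_3=tY_3Y_4$ gives $\tau_2\tau_1=t^2\tau_1\tau_2$.

Compare the boundaries of the two sides of \eqref{opposite} at each end of $\alpha$ and $\beta$. On $S$ this gives
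\[
G_3=\tau_1,\qquad G_2=G_1\tau_1,\qquad G_3=G_2\tau_2,\qquad G_4=G_1\tau_2.
\]
Hence $G_1=t^2\tau_2^{-1}$, $G_2=t^2\tau_2^{-1}\tau_1$ and $G_4=t^2$ on $S$. Lemma~\ref{relations} now yields
\begin{align}
Fx^ky^lv&=x^{k+1}y^l(1-t^{k+2l}\tau_1)v+t^kx^ky^{l+1}(1-t^l\tau_2)v,\label{homF}\\
Ex^ky^lv&=[k]x^{k-1}y^l(1-t^{k+1}\tau_2^{-1})v+t^{k+2}[l]x^ky^{l-1}\tau_2^{-1}(1-t^{l-1}\tau_1)v.\label{homE}
\end{align}
All this holds in the generic situation too.

Each $\tau_i$ is a power of $t$ times the square of a curve operator. So $S$ has a basis $(v_i)_{i\in\Z/p}$ with $\tau_1v_i=t^{-i}v_i$ and $\tau_2v_i=t^2v_{i+2}$. Define a linear isomorphism $M\to\ad$ by
\[
x^ky^lv_i\longmapsto t^{-l}[r-1][r-2]\cdots[r-l]\;F^kK^{i-2l}E^{r-1-l}\qquad(0\leq k,l<r).
\]
It preserves weights. Using $[r-l]=-t^{-l}[l]$, one checks that it carries the four terms of \eqref{homF} to the four terms of \eqref{adF}, and those of \eqref{homE} to those of \eqref{adE}.

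It remains to compare the $r$-th divided powers. In the generic situation, each of these formulas is a sum of four monomial operators. They can be ordered, in the same way on both sides, so that $Z_jZ_i=tZ_iZ_j$ for $i<j$. The $r$-th divided power is then
\[
\sum_{k_1+\dots+k_4=r}Z_1^{(k_1)}Z_2^{(k_2)}Z_3^{(k_3)}Z_4^{(k_4)}.
\]
The terms with all $k_i<r$ are well defined on $M$ and correspond under our isomorphism. Consider the four terms $Z_i^{(r)}$. For \eqref{homF} and \eqref{homE}, they cancel in pairs after specialization, because $\tau_1^r=\tau_2^r=1$ and $(-1)^rt^{r(r-1)/2}=-1$. For \eqref{adF} and \eqref{adE}, the two that raise an exponent cancel in the same way, and the two that lower an exponent by $r$ vanish on $\mathfrak u$. This proves (1) for the torus.

In the basis of cells $x^{(k)}y^{(l)}v$, formula \eqref{homF} acquires the factors $[k+1]$ and $[l+1]$. The operators $x^{(r)},y^{(r)}$ commute with $\Gamma$, and $W_*=M\otimes\kk[x^{(r)},y^{(r)}]$. This proves (3) for the torus.

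\emph{Boundary connected sums.} Let $z_1,z_2$ be monomials of degrees $m_1,m_2$ in the two summands. Let $w_1$ be the weight of the empty configuration in the first summand. Lemma~\ref{relations} gives
\[
F(z_1z_2)=(Fz_1)z_2+t^{m_1}z_1Fz_2,\qquad E(z_1z_2)=(Ez_1)z_2+t^{m_1-w_1}z_1Ez_2.
\]
If we identify $z_1\otimes z_2$ with $q^{w_1m_2}z_1z_2$, these formulas become the coproduct of $U$. They also hold in the generic situation, once $w_1$ is changed by a multiple of $2r$. So the divided powers follow the coproduct too. This proves (1) and (3) in general.

Finally, $E^{(k)}$ only lowers the numbers of points on the arcs, and $F^{(k)}$ only raises them. So the monomials with non-zero image in $M$ span a subspace of $W_!$ stable under the $E^{(k)}$. Likewise the cells not in $M$ span a $\Gamma$-submodule of $W_*$. This proves (2).
\end{proof}

Write $J_{b,j}(\Sigma;\ua)$ for $J_{b,j}(M(\Sigma;\ua))$.

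\begin{corollary}\label{corimage}
Every highest weight vector of $M$ is the image of a compact cycle of $\Conf_m(C)$. If the weight \eqref{weight} equals $b\in\Lambda$, then $\im(H^m_c\to H^m)$ is canonically $J_{b,0}(\Sigma;\ua)$.
\end{corollary}

\begin{proof}
By Propositions~\ref{propbar} and \ref{propM}(2), $H^m_c$ surjects onto the highest weight vectors of $M_w$, and $(M/\Gamma_+M)_w$ injects into $H^m$. For $w=b$ these two spaces are $\Hom_U(V_b,M)$ and the dual of $\Hom_U(M,V_b)$. The map between them is the composition pairing. By Corollary~\ref{cordim}, its kernel consists of the maps into a projective summand.
\end{proof}

\subsection{The action of tangles}

\begin{proposition}\label{proptangle}
For points of color $1$, the spaces $J_{b,j}(\Sigma;1,\dots,1)$ form an equivariant functor on $\Sk(\Sigma)$. Its value on points colored by $\ua$ is $J_{b,j}(\Sigma;\ua)$. It comes from a $U$-linear action of tangles on $M$, compatible with boundary connected sums.
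\end{proposition}

\begin{proof}
Framed braids act on $M$ by parallel transport. A full turn of a framing acts by $\zeta^3=-A^3$.

For a disk with two points, $M=V_1\otimes V_1=V_2\oplus V_0$. The summand $V_2$ is generated by the empty configuration. The summand $V_0$ is spanned by Bigelow's figure-eight cycle $z$, whose image in $W_*$ is a non-zero multiple of the segment joining the two points. The half-twist $\sigma$ acts on the empty configuration by $-\zeta=A$, the sign coming from $\epsilon$. It rotates the segment and reverses its orientation, so it acts on $z$ by $\zeta^{1-2-2}=-A^{-3}$. Hence
\begin{equation}\label{kauffman}
\sigma=A+A^{-1}e,
\end{equation}
where $e$ is $\delta=-q-q^{-1}$ times the projector onto $V_0$. On $V_1^{\otimes3}$ these operators satisfy the Temperley--Lieb relations.

Let $D\subset\Sigma$ be a parametrized disk without marked points. Adding a point of color $0$ does not change $M$, so every class of $M$ is represented by a cycle avoiding $D$. Define $\cupp_D$ by placing two points of color $1$ in $D$ and multiplying such a cycle by $z$. This makes sense for $\cL$, since the total charge added is $0$.

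If $D$ lies in the last summand of $\Sigma$, this construction is $\mathrm{id}\otimes(V_0\hookrightarrow V_1\otimes V_1)$, up to a non-zero constant. The same holds in any summand: moving the new point past $m_2$ later points produces $t^{m_2}$, which is exactly the change in the factor $q^{w_1m_2}$. Every disk is isotopic to one in such a position. So $\cupp_D$ is well defined, injective and $U$-linear. By construction it is natural under isotopies and diffeomorphisms, and cups in disjoint disks commute.

Define $\capp_D$ by $e=\cupp_D\capp_D$. Since $\cupp_D$ is injective, caps are also natural, and they commute with cups and caps in disjoint disks. Moreover $\capp_D\cupp_D=\delta$.

By Morse theory for the height function, framed tangles in $\Sigma\times[0,1]$ are generated by braids, cups and caps. Besides naturality and commutation, there are two relations. The first is invariance of a cup or cap under a half-turn of its disk, with the framings restored. It holds because $(-A^3)(-A^{-3})=1$. The second is the cancellation of a cup with a cap. Naturality gives $\cupp_{23}=\sigma_1\sigma_2\cupp_{12}$, and $e_1e_2e_1=e_1$ gives $\capp_{12}e_2\cupp_{12}=1$. Therefore
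\[
\capp_{12}\cupp_{23}=-A^{-3}(A\delta+A^{-1})=1.
\]
The mirror relation is proved in the same way. So tangles act, and by \eqref{kauffman} they satisfy the skein relations.

The idempotent $f_a$ acts on $V_1^{\otimes a}$ as the projector onto $V_a$. Thus $f_{r-1}$ has projective image in $M$, and it acts by zero on $J_{b,j}$. Finally, split a point of color $a$ into $a$ points of color $1$ inside a small disk. The inclusion of the complement of this disk induces $V_a\hookrightarrow V_1^{\otimes a}$ on the corresponding factor of $M$. This identifies the values on colored points. Equivariance follows from Lemma~\ref{lift}.
\end{proof}

\section{The geometric construction of the modular functors}\label{secproofs}

\subsection{The multiplicity spaces}

\begin{theorem}\label{thmC}
For $b\in\Lambda$ and $0\leq j\leq g$, there is an isomorphism of equivariant functors $J_{b,j}\simeq\cV^b\otimes\Prim^{g-j}$. In particular
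\[
J_{b,j}(\Sigma;a_1,\dots,a_n)\simeq\cV_g(b,a_1,\dots,a_n)\otimes\Prim^{g-j}.
\]
\end{theorem}

For $j<g$ we need three known results.
\begin{itemize}
\item For $g\geq3$, a representation $\Mod(\Sigma)\to\mathrm{GL}_{2g}(\CC)$ is trivial or conjugate to the symplectic one (Korkmaz \cite{Kor}).
\item For $g\geq2$, the quotient of the Torelli group of $\Sigma$ by the subgroup generated by separating twists, including the boundary twist, is abelian (Johnson \cite{Joh}; see also \cite{Put}).
\item For $g\geq2$, a finite-dimensional complex representation of $\Sp_{2g}(\Z)$ agrees on a subgroup of finite index with an algebraic representation of $\Sp_{2g}(\CC)$ (superrigidity \cite{BMS,Marg}).
\end{itemize}

\begin{proof}
By Corollary~\ref{cordim} and Propositions~\ref{propM}, \ref{proptangle} and \ref{recognition},
\[
J_{b,j}\simeq\cV^b\otimes\cN^g_{b,j},\qquad\dim\cN^g_{b,j}=\dim\Prim^{g-j}.
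\]
For $j=g$ this dimension is $1$ and the theorem is proved. This is the only case used for Theorem~\ref{thmA}.

The scalar ambiguity in the action of a diffeomorphism on $\cN^g_{b,j}$ does not depend on $j$. We normalize it so that the action on $\cN^g_{b,g}$ is trivial. All the $\cN^g_{b,j}$ become linear representations of $\Mod(\Sigma)$. It suffices to identify them over $\CC$.

\emph{Step 1: restriction to subsurfaces.} Write $\Sigma$ as the boundary sum of $\Sigma'$ and $\Sigma''$, of genera $g'$ and $g''$, and of a disk with one point of color $b$. By Proposition~\ref{propM},
\begin{equation}\label{split}
J_{b,j}(\Sigma;b)=\bigoplus J_{b',j'}(\Sigma')\otimes J_{b'',j''}(\Sigma'')\otimes J_{b,j}(L_{b',j'}\otimes L_{b'',j''}\otimes V_b).
\end{equation}
This is compatible with links and diffeomorphisms in $\Sigma'$ and $\Sigma''$. The simple module $\cV_{g'}(0)\otimes\cV_{g''}(0)$ over the two algebras of links occurs exactly once in $\cV_g(b,b)$, by gluing and Lemma~\ref{lemskein}. Taking its multiplicity space in \eqref{split} gives
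\begin{equation}\label{restriction}
\cN^g_{b,j}\big|_{\Mod(\Sigma')\times\Mod(\Sigma'')}\simeq\bigoplus_{j',j''}\cN^{g'}_{0,j'}\otimes\cN^{g''}_{0,j''}\otimes\Hom_{\SL_2}(S^j,S^{j'}\otimes S^{j''}).
\end{equation}

\emph{Step 2: genus one.} We first show that $\cN^2_{0,1}$ is non-trivial. Take $g'=g''=1$ and $b=0$. Let $f$ exchange slightly shrunk copies of $\Sigma'$ and $\Sigma''$. It preserves $\cV_1(0)\otimes\cV_1(0)\subset\cV_2(0)$. If it acted trivially on $\cN^2_{0,1}$, it would therefore preserve the summand $J_{0,0}(\Sigma')\otimes J_{0,1}(\Sigma'')$ of \eqref{split}.

By Corollary~\ref{corimage}, a non-zero element of this summand is represented by a compact cycle with $r-1$ points in $\Sigma'$ and none in $\Sigma''$. Its image under $f$ has no point in $\Sigma'$, so its first tensor factor has weight $2r-2$. It thus lies in the summands with $(b',j')=(0,1)$, a contradiction.

By \eqref{restriction}, the $6$-dimensional representation $\cN^3_{0,2}$ is non-trivial. By Korkmaz's theorem it is the symplectic one. Its restriction to one handle is the sum of $\cN^1_{0,0}$ and four trivial representations. So $\cN^1_{0,0}$ is the standard representation of $\SL_2(\Z)$. Together with \eqref{restriction} for $g''=0$, this proves the theorem for $g=1$.

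Iterating \eqref{restriction} and comparing with \eqref{lefschetz}, we find that $\cN^g_{b,j}$ and $\Prim^{g-j}$ have isomorphic restrictions to the product of the mapping class groups of the $g$ handles. In particular non-separating twists act unipotently.

\emph{Step 3: induction on $g\geq2$.} Separating twists of genus less than $g$ act trivially, by \eqref{restriction} and induction. The boundary twist acts by a scalar on compact cycles, hence on $J_{b,j}$ by Corollary~\ref{corimage}. It also acts by a scalar on $\cV^b$, and so on $\cN^g_{b,j}$. By Johnson's theorem, the Torelli group has solvable image.

Let $\cN'$ be a composition factor of $\cN^g_{b,j}$, and let $G$ be the Zariski closure of the image of $\Mod(\Sigma)$ in $\mathrm{GL}(\cN')$. Non-separating twists generate $\Mod(\Sigma)$, and they act unipotently. As $G$ acts irreducibly, it is connected and semisimple. The image of the Torelli group is a solvable normal subgroup of a dense subgroup of $G$. It is therefore central, and consists of scalars.

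So $\Sp_{2g}(\Z)$ acts on $\End(\cN')$. By superrigidity this action agrees with an algebraic one on powers of transvections. Transvections are unipotent for both actions, so the actions coincide. We obtain an algebraic map $\Sp_{2g}(\CC)\to\mathrm{PGL}(\cN')$, which lifts to $\SL(\cN')$. The lift agrees with the given representation on non-separating twists, since both are unipotent there.

Thus the semisimplification of $\cN^g_{b,j}$ is an algebraic representation of $\Sp_{2g}$. By Step 2 it has the same character as $\Prim^{g-j}$ on $\SL_2^g$, which contains a maximal torus. Since $\Prim^{g-j}$ is irreducible, $\cN^g_{b,j}\simeq\Prim^{g-j}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thmA}}

Set $i=m-N=2d+1-g\geq1$. The weight \eqref{weight} is
\[
w=r-2-a_0+(g-i)r.
\]
By Proposition~\ref{propbar}, we must compute $\Tor^\Gamma_k(\kk,W_*)_w$ for $k\geq i$. Put $R_k=\Tor_k^{\Gamma_0}(\kk,W_*)$. Since $\Gamma=\Gamma_0\otimes\kk[F^{(r)}]$, there are natural exact sequences
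\begin{equation}\label{koszul}
(R_k)_{w+2r}\to(R_k)_w\to\Tor_k^\Gamma(\kk,W_*)_w\to(R_{k-1})_{w+2r}\xrightarrow{F^{(r)}}(R_{k-1})_w.
\end{equation}

For $c\in\Lambda$, let $I(c,j)$ be the indecomposable graded $\Gamma_0$-module with weights $c+jr,c-2+jr,\dots,-c+jr$. It has a periodic resolution, with differentials $F^{c+1}$ and $F^{r-1-c}$. So $\Tor_k^{\Gamma_0}(\kk,I(c,j))$ is one-dimensional, of weight
\begin{equation}\label{strings}
c+(j-k)r\quad(k\text{ even}),\qquad r-2-c+(j-k)r\quad(k\text{ odd}).
\end{equation}

By (Q1), $L(c+jr)$ restricts to $I(c,j)\oplus I(c,j-2)\oplus\dots\oplus I(c,-j)$. By Proposition~\ref{propM} and Corollary~\ref{cordim}, $W_*$ is thus the sum of a free $\Gamma_0$-module and of modules $I(c,j)$ with $j\leq g$. Those with $j=g$ come from the summands $L_{b,g}$ of $M$, one from each.

Hence for $k\geq1$ all weights of $R_k$ are less than $(g-k+1)r$. For $k>i$, the sequence \eqref{koszul} gives $\Tor^\Gamma_k(\kk,W_*)_w=0$. This is the vanishing statement.

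For $k=i$ the first term of \eqref{koszul} vanishes. If $i\geq2$, the fourth term vanishes too. If $i=1$, we claim that the last map is injective. In that case $g=2d\geq2$, so $w\geq0$. By Proposition~\ref{propM}(3), it is enough to show that $F^{(r)}$ is injective on $Z'/FZ'$ in weights at least $2r$, for $Z'$ simple or indecomposable projective. By (Q1) and (Q2), $Z'=Z\otimes L(jr)$ where $Z$ has weights at most $2r-2$. Then $Z'/FZ'=(Z/FZ)\otimes L(jr)$. Filter this space by the weight of the first factor. On the graded pieces, $F^{(r)}$ acts up to sign through $L(jr)$ alone. It does so in positive weights of $L(jr)$, where it is injective. This proves the claim.

In all cases $\Tor_i^\Gamma(\kk,W_*)_w=(R_i)_w$. Since $g-i$ is odd, \eqref{strings} shows that exactly the summands $L_{a_0,g}$ contribute to this space. So the equivariant evaluation map
\[
J_{a_0,g}(\Sigma;\ua)\otimes\Tor_i^{\Gamma_0}(\kk,L_{a_0,g})_w\longrightarrow(R_i)_w
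\]
is an isomorphism. The second factor is one-dimensional, and the first is $\cV_g(a_0,\dots,a_n)$ by Theorem~\ref{thmC}.\qed

\begin{remark}\label{sharp}
For each $g$ and each smaller $d$, the theorem fails for some coloring.
\begin{itemize}
\item If $2d<g-1$, then $N>m$ and $H^N=0$.
\item If $2d=g-1$, take $n=0$ and $a_0=0$. Then $H^N$ contains $(M/\Gamma_+M)_w$. Besides the summands $L_{0,g}$, the projective summand $\End(V_{r-1})^{\otimes g}$ of $M$ contributes to this space, since its Weyl character contains every even highest weight between $0$ and $2g(r-1)$.
\item If $g=d=0$, take $a_0=0$ and $2r-2$ points of color $1$. Then $T_0$ is a summand of $M$. Its highest weight vector lies in the kernel of the last map of \eqref{koszul}, and gives an extra class.
\end{itemize}
\end{remark}

\subsection{Proof of Theorem~\ref{thmB}}

Here the weight \eqref{weight} is $a_0$. The isomorphism follows from Corollary~\ref{corimage} and Theorem~\ref{thmC} with $j=0$.

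We compare the forms, first for points of color $1$. Braids preserve $s$. The two eigenvalues of $\sigma$ are distinct roots of unity, so $e$ is self-adjoint.

Apply Corollary~\ref{corimage} with an extra point of color $0$. It shows that every class of $\cH$ is represented by a compact cycle avoiding a given small disk $D$. Hence $\cupp_D$ multiplies $s$ by $\pm s(z,z)$, with a sign depending only on $m$. This number is non-zero, by the same corollary for the disk with two points. Rescale $s$ by a constant depending on the number of marked points, so that cups multiply it by $\delta$. Then
\[
s(\cupp\,u,v)=\delta^{-1}s(\cupp\,u,ev)=\delta^{-1}s(\cupp\,u,\cupp\,\capp\,v)=s(u,\capp\,v),
\]
and similarly in the other variable. So the adjoint of a tangle for $s$ is its reflection, as it is for $h$.

By Lemma~\ref{lemskein} and Schur's lemma, $s=h\otimes Q'$ for a non-degenerate sesquilinear form $Q'$ on $\Prim^g$. The group $\Sp_{2g}(\Z)$ preserves $Q'$ up to scalars. As it is generated by unipotent elements, it preserves $Q'$. So $Q'$ is proportional to $Q$.

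For general colors, split each $x_i$ into $a_i$ points of color $1$. The resulting inclusions preserve $s$, and they preserve $h$ up to a non-zero constant. The statement follows by restriction.\qed

\section{Integral variations of Hodge structures}\label{secHodge}

We prove Corollary~\ref{corHodge}, following the treatment of genus $0$ in \cite{God24}.

The curves parametrized by $\mathcal M$ carry tangent vectors at their marked points. Placing $m$ points near $x_0$, along its tangent vector, gives a continuous section of the family of configuration spaces. So the fundamental group of the total space is $\pi_1(\Conf_m(C))\rtimes\pi_1(\mathcal M)$.

On the fiber of $\cL$ at this section, the lifts of Lemma~\ref{lift} normalize the finite Heisenberg group. They are therefore scalar on a subgroup of finite index of $\pi_1(\mathcal M)$. We normalize them to be the identity there. Over the corresponding cover, which we may take to be a variety, $\cL$ extends to the total space with the same finite monodromy group.

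Thus $R^k\pi_*\cL$ is a direct summand of the cohomology of a family of finite \'etale covers of configuration spaces. It carries an integral variation of mixed Hodge structures. Its graded pieces for the weight filtration are polarizable and of geometric origin. In particular, they and their sub-local systems have determinants of finite order \cite[4.2]{Del}.

The determinant of $\cV$ also has finite order, since Dehn twists and the central element act with finite order. So the rank one twists left undetermined by Theorems~\ref{thmA} and \ref{thmB} have finite order. They disappear on a further finite cover, and this gives both isomorphisms.

The local system $\cV$ is semisimple (see \cite{God25}). On the cover it is therefore isomorphic to the sum of the graded pieces of $R^N\pi_*\cL$. On $\mathcal M$ it is a direct summand of the pushforward of this sum. So it is of geometric origin and integral, which proves (1).

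For (2), the image of $R^m\pi_!\cL$ in $R^m\pi_*\cL$ is pure of weight $m$. The space $\Conf_m(C)$ and its finite covers are smooth and affine. Each thus has a smooth compactification with an ample divisor supported on the boundary. Compactly supported classes are killed by cup product with this divisor, so in degree $m$ they are primitive. By the Hodge--Riemann relations, $(-1)^{m(m-1)/2}s$ is a polarization. By Theorem~\ref{thmB}, it is a multiple of $h\otimes Q$.\qed

\end{document}
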